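\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tgs}{T_{\mathrm{gs}}}

\title{Mixing of the low-temperature Potts dynamics\\ from a ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

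\begin{document}
\maketitle

\begin{abstract}
We consider single-site Glauber dynamics for the ferromagnetic $q$-state Potts model on the $d$-dimensional torus with $N$ sites. At low temperature this chain mixes slowly from a worst-case start. Helmuth, Perkins and Regts (2020) conjectured that it is nevertheless an efficient sampler when started from a uniformly random monochromatic configuration. We prove that for all $d,q\ge2$ and all sufficiently low temperatures, it reaches equilibrium from this start in $N^{1+o(1)}$ steps. For $q\ge3$ the chain is not monotone, and to our knowledge no polynomial bound was known in any dimension. The proof combines a log-Sobolev inequality for configurations with small contours with a multiscale argument showing that large contours remain rare.
\end{abstract}

\section{Introduction}

We study the simplest Markov chain for sampling from the Potts model, in the regime where several phases coexist. The chain cannot move between phases in polynomial time. The question is whether it equilibrates quickly inside the phase where it starts.

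Fix integers $d,q\ge2$. Let $\T=(\Z/n\Z)^d$ and $N=n^d$. A configuration $\sigma$ gives each site a color in $\Z_q=\Z/q\Z$. An edge \emph{disagrees} if its endpoints have different colors, and $H(\sigma)$ is the number of disagreeing edges. The Potts distribution at inverse temperature $\beta$ is
\[
\mu(\sigma)=\frac1Z e^{-\beta H(\sigma)}.
\]
One step of the Glauber dynamics does the following:
\begin{itemize}
\item Pick a uniformly random site $x$.
\item Resample the color of $x$ from $\mu$, conditionally on the colors of all other sites.
\end{itemize}
Let $P$ be the transition matrix. For large $\beta$, the $q$ monochromatic configurations, or \emph{ground states}, are separated by bottlenecks, and the worst-case mixing time is exponential in a power of $n$; see~\cite{BCT} and the references there. Let $\nu_0$ be the uniform distribution on the ground states, and define
\[
\Tgs(\delta)=\min\{j\ge0:\|\nu_0P^j-\mu\|_{\mathrm{TV}}\le\delta\}.
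\]

Helmuth, Perkins and Regts~\cite{HPR} gave a polynomial-time sampler for large $\beta$, based on truncated cluster expansions. They conjectured that Glauber dynamics from $\nu_0$ is also an efficient sampler, with $O(N\log N)$ as the suggested running time.

There has been progress of two kinds. The first concerns the Ising model, $q=2$, where the dynamics is monotone. Gheissari and Sinclair~\cite{GS} proved, for all $\beta>\beta_c$, that $\Tgs$ is $N^{1+o(1)}$ when $d=2$ and at most quasi-polynomial when $d\ge3$. Monotonicity lets them compare the chain started from all-plus with a stationary chain, and thereby confine it to the plus phase.

The second kind changes the chain. Chen, Galanis, Goldberg, Perkins, Stewart and Vigoda~\cite{CGGPSV} analyzed polymer dynamics, as well as a Glauber dynamics that is forbidden to create large polymers. Bergamaschi, Gheissari and Liu~\cite{BGL} proved rapid mixing within a phase for a block dynamics on the four-dimensional toric code. Neither approach shows that the unrestricted single-site Potts chain stays in its phase. The ground state has probability $e^{-\Theta(N)}$, so equilibrium estimates on large droplets do not transfer to it.

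Our main result holds for every number of colors and in every dimension.

\begin{theorem}\label{thm:main}
For all $d,q\ge2$ there are $\beta_0=\beta_0(d,q)$ and $a=a(d)>0$ with the following property. For each $\beta\ge\beta_0$ there is $C=C(d,q,\beta)$ such that, for all large $n$,
\[
\Tgs(N^{-10})\le N\exp\big(C(\log N)^{1-a}\big)=N^{1+o(1)}.
\]
\end{theorem}

We deduce this from a decay estimate for the continuous-time chain, in which each site is updated at rate one.

\begin{theorem}\label{thm:decay}
Let $\beta\ge\beta_0$, and let $f_t$ be the density with respect to $\mu$ of the continuous-time chain started from $\nu_0$. There are $c,C>0$, depending on $d,q,\beta$, such that for $3\le t\le n/C$,
\[
\log\mu(f_t^2)\le CN\exp\big(-c(\log t)^{1+2a}\big).
\]
The same bound holds for all $t\ge3$ on a cube of $N$ sites with boundary color $0$, started from the all-$0$ configuration.
\end{theorem}

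Taking a cube of side proportional to $t$ and using finite speed of propagation, we also see that the dynamics on $\Z^d$ started from a ground state converges to the corresponding Gibbs measure.

\begin{remark}
Theorem~\ref{thm:main} establishes the conjectured efficiency and the conjectured exponent. It does not give the finer bound $O(N\log N)$. As in the conjecture, $\beta$ is assumed to be large. We make no claim about temperatures near the critical point.
\end{remark}

\subsection{Relation to recent work}

Blanca, Gheissari, Park and Zhang~\cite{BGPZ} recently obtained an $N^{1+o(1)}$ relaxation time for Potts dynamics on the torus for all $\beta<\beta_c$. At low temperature, Gheissari and Sly~\cite{GSly} proved rapid phase ordering for the Ising model on $\Z^2$, and Galanis and \v Stefankovi\v c~\cite{GaSt} analyzed hard-core dynamics from an extremal start. Both of these low-temperature results concern monotone chains.

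Our plan comes from the work of Gheissari, Lee and Vigoda~\cite{GLV} on biased adjacent transpositions. Their chain is also non-monotone, and its spatial mixing also fails under worst-case pinnings. They identify a set of \emph{localized} configurations, show that the chain stays in it, and prove spatial mixing only there. Inside that set they boost a weak bound at small scales to a strong log-Sobolev inequality. They obtain localization by comparison with an exclusion process. We know of no comparison process for the Potts model, and instead derive localization at each scale from mixing at the previous scale.

\section{Proof overview}

The proof has three stages.
\begin{enumerate}
\item A bound on small domains. A domain with a monochromatic boundary of size $A$ has relaxation time at most $\exp(C\beta A^{1-c})$. This is much smaller than the inverse probability of a droplet of that size.
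\item Boosting within the localized set. This bound yields a log-Sobolev inequality, uniform in the volume, for the contours of size at most $\ell$.
\item Recursion. If the chain is locally close to equilibrium, then contours larger than $\ell$ stay rare long enough for the smaller ones to mix. The chain is then closer to equilibrium, and we can double $\ell$.
\end{enumerate}

From now on, $C$ and $c$ denote positive constants that depend only on $d$ and $q$, and \emph{not} on $\beta$. We always assume that $\beta\ge20$ is large in terms of $d$ and $q$. Distances are in the $\ell^\infty$ norm, and the distance between edge sets is the distance between their sets of endpoints.

\subsection{Localized configurations}

We use configurations on $\T$ and finitely supported configurations on $\Z^d$. The gradient of $\sigma$ assigns $\sigma(y)-\sigma(x)\in\Z_q$ to the oriented edge $(x,y)$. Two edges \emph{touch} if they lie on a common unit square. Connectivity of edge sets always refers to this relation. Connectivity of sets of sites refers to nearest neighbors.

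\begin{definition}
A \emph{contour} of $\sigma$ is a connected component of its disagreeing edges, labeled by the gradient. Its size $|\gamma|$ is its number of edges. Given $\ell$, a contour is \emph{small} if $|\gamma|\le\ell$ and \emph{large} otherwise. We write $Y=Y_\ell(\sigma)$ for the set of large contours, and call $\sigma$ \emph{$\ell$-localized} if $Y=\emptyset$.
\end{definition}

The recursion involves subsystems with a frozen boundary. For $U\subseteq\T$, or for finite $U\subset\Z^d$, let $\mu_U$ be the Potts distribution on configurations that vanish off $U$. The dynamics on $U$ has Dirichlet form
\[
\cE_U(g)=\sum_{x\in U}\mu_U(\Var_x g),
\]
where $\Var_x$ is the variance given all colors except that of $x$.

\begin{definition}
A set $U\subseteq\T$ is \emph{$\ell$-admissible} if every component of $\T\setminus U$ has more than $(6\ell)^d$ sites.
\end{definition}

The whole torus is admissible, and intersections of $\ell$-admissible sets are $\ell$-admissible.

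\subsection{Mixing within the localized set}

Call a finite set $D\subset\Z^d$ \emph{$A$-regular} if its complement is connected, and if its diameter and its number of boundary edges are both at most $A$. Put
\[
\kappa=\frac1{20d^2},\qquad \alpha=\frac{\kappa}{4d}.
\]

\begin{proposition}\label{prop:gap}
If $D$ is $A$-regular, then for all $g$,
\[
\Var_{\mu_D}(g)\le\min\big\{C_A,\ \exp(C\beta A^{1-\kappa/2})\big\}\,\cE_D(g),
\]
where $C_A$ depends only on $A,d,q$.
\end{proposition}

The main input is a one-sided spatial mixing estimate between distant layers of $D$, Lemma~\ref{lem:ratio}. Boosting Proposition~\ref{prop:gap} gives the following inequality. Here $\Ent(f)=\E[f\log f]-\E f\log\E f$.

\begin{proposition}\label{prop:lsi}
There are numbers $T(\ell)$, with $1\le T(\ell)\le\min\{C_\ell\beta,\exp(C\beta\ell^{1-\alpha})\}$ and $C_\ell$ depending only on $\ell,d,q$, such that the following holds. If $n\ge20\ell$, $U$ is $\ell$-admissible, and $g$ is a function of the gradient, then
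\[
\mu_U\big[\Ent(g^2\mid Y)\big]\le T(\ell)\,\cE_U(g).
\]
\end{proposition}

Both propositions are proved in Section~\ref{sec:lsi}.

\subsection{Staying localized}

Start the continuous-time dynamics on $U$ from the all-$0$ configuration if $U\ne\T$, and from $\nu_0$ if $U=\T$. Let $f^U_t$ be its density with respect to $\mu_U$. In both cases this is a function of the gradient. Define
\[
F_p(U,t)=\log\mu_U\big[(f_t^U)^p\big],\qquad
G_p(U,t)=\log\mu_U\big[\mu_U(f_t^U\mid Y)^p\big].
\]
Then $0\le G_p\le F_p$. The quantity $F_p$ is non-increasing in $t$ and non-decreasing in $p\ge1$. Proposition~\ref{prop:lsi} will show that $F_p$ relaxes to $G_p$, which is the contribution of the large contours. The next statement bounds that contribution.

\begin{proposition}\label{prop:persist}
There are $c_1\in(0,1)$ and $C_1$, depending only on $d,q$, such that the following holds. Let $2\le p<p'\le3$ and $\delta=p'-p$. Let $t\ge0$, and let the integers $\ell,L$ satisfy
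\begin{equation}\label{eq:conditions}
\max\{50dt,\beta\ell\}\le L\le n,\qquad (2L)^d\le e^{\beta\ell/4},\qquad \delta\beta\ell\ge C_1.
\end{equation}
Suppose that $F_{p'}(V,t)\le|V|/(2L)^d$ for every $\ell$-admissible $V$. Then for every $\ell$-admissible $U$,
\[
G_p(U,t)\le e^{-c_1\delta\beta\ell}\,|U|.
\]
\end{proposition}

This is proved in Section~\ref{sec:persist}. Each application lowers the exponent by $\delta$, and the recursion needs $\delta\beta\ell$ to exceed a multiple of $\log T(2\ell)$. The power saving in Proposition~\ref{prop:lsi} makes these losses summable over dyadic $\ell$. A bound of the form $T(\ell)\le e^{C\ell}$ would not suffice for this argument. The recursion is carried out in Section~\ref{sec:recursion}.

\section{Spatial mixing at equilibrium}

\subsection{The contour gas}

All disagreeing edges of a unit square belong to one contour. Hence the labels of a contour $\gamma$ sum to zero around every unit square. On $\Z^d$, it follows that $\gamma$ is the gradient of a unique finitely supported configuration $\sigma_\gamma$. We call $\inn\gamma=\{x:\sigma_\gamma(x)\ne0\}$ its \emph{interior}. The interior lies in the bounding box of $\gamma$. Small contours on $\T$ have interiors in the same sense when $n\ge20\ell$.

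We use the following standard counting bounds. At most $C^j$ contours of size $j$ touch a given edge, and at most $C^j$ have a given site in their interior. Given $i$ edges, there are at most $C^{i+j}$ labeled edge sets of size $j$ all of whose components touch one of the given edges. A connected set of $j$ edges meets at most $C\lceil j/K\rceil$ boxes of a grid whose boxes have sides at least $K$.

Let $w_\gamma=e^{-\beta|\gamma|}$. The \emph{gas} on a finite set $\cP$ of contours is the distribution on families of mutually non-touching contours from $\cP$, with weight $\prod w_\gamma$. Let $\Xi(\cP)$ be its partition function. For an edge set $E$, let $\Psi_\cP(E)\le0$ be the logarithm of the probability that no contour of the gas touches $E$.

For large $\beta$ we have $\sum_{\gamma\text{ touches }e}w_\gamma e^{2|\gamma|}\le1$ for every edge $e$. Under this condition, the theorem of Koteck\'y and Preiss~\cite{KP} gives
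\begin{equation}\label{eq:KP}
\Psi_\cP(E)=-\sum_{\substack{\Gamma\subseteq\cP\\ \Gamma\text{ touches }E}}\Phi(\Gamma),
\qquad
\sum_{\Gamma\text{ touches }e}|\Phi(\Gamma)|\,e^{\|\Gamma\|}\le1 .
\end{equation}
Here $\Gamma$ ranges over finite sets of contours with connected union, and $\|\Gamma\|=\sum_{\gamma\in\Gamma}|\gamma|$. The coefficients $\Phi(\Gamma)$ do not depend on $\cP$ and are invariant under lattice symmetries. For infinite $\cP$ we define $\Psi_\cP$ by this series.

\begin{lemma}\label{lem:psi}
The following hold for every integer $b\ge1$.
\begin{enumerate}
\item $0\le\Psi_\cP(E)-\Psi_\cP(E\cup E')\le|E'|$.
\item If the sets $E_i$ are at mutual distance at least $b$, and $E=\bigcup_iE_i$, then $|\Psi_\cP(E)-\sum_i\Psi_\cP(E_i)|\le3e^{-b}|E|$.
\item If $\cP$ and $\cP'$ contain the same contours among those whose interiors lie within distance $b$ of $E$, then $|\Psi_\cP(E)-\Psi_{\cP'}(E)|\le3e^{-b}|E|$.
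\end{enumerate}
\end{lemma}

\begin{proof}
The lower bound in item 1 follows from the definition, and the upper bound from~\eqref{eq:KP}. In item 2, only sets $\Gamma$ touching two of the $E_i$ contribute, and these have $\|\Gamma\|\ge b-1$. In item 3, only sets with $\|\Gamma\|>b$ contribute. Both items now follow from~\eqref{eq:KP}.
\end{proof}

For $D\subseteq\Z^d$, let $\cP(D)$ be the set of contours with interior in $D$. Write
\[
\Psi_D=\Psi_{\cP(D)},\qquad \wt_D(E)=e^{-\beta|E|+\Psi_D(E)},\qquad \wt=\wt_{\Z^d}.
\]
For a configuration $\eta$, we write $\wt_D(\eta)$ for the weight of its set of disagreeing edges.

\subsection{A correlation inequality}

Let $D\subset\Z^d$ be finite, and let $s$ be a finitely supported configuration vanishing on $D$. Define $Z_D(s)=\sum e^{-\beta H(\sigma)}$, where the sum is over all $\sigma$ equal to $s$ off $D$, and $H$ counts all disagreeing edges of $\Z^d$.

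\begin{lemma}\label{lem:fkg}
If $s,u$ vanish on $D$, then $Z_D(s+u)Z_D(0)\ge Z_D(s)Z_D(u)$. If $D\subseteq D'$ and $s$ vanishes on $D'$, then
\[
\frac{Z_D(s)}{Z_D(0)}\le\frac{Z_{D'}(s)}{Z_{D'}(0)}.
\]
\end{lemma}

\begin{proof}
Take a large box, identify all its sites outside $D$, and consider the random-cluster measure with parameters $1-e^{-\beta}$ and $q$. Expanding the edge weights shows that $Z_D(s)/Z_D(0)$ is the probability that no open path of the original box joins two sites off $D$ with different values of $s$. This event is decreasing. If it holds for $s$ and for $u$, then it holds for $s+u$. Decreasing events are positively correlated under random-cluster measures with $q\ge1$~\cite[Theorem 3.8]{Grimmett}, which proves the first claim. Summing it over all $u$ supported on $D'\setminus D$ gives the second.
\end{proof}

\subsection{Interfaces in a column}

We call $x_1$ the \emph{level} of the site $x$. Our next goal is to show that confining an interface to a thin range of levels costs much less than its area. Replacing the interface by a flat one does not achieve this, because it loses entropy proportional to the area. We instead cut the interface into columns, select the best boundary pattern for one column, and repeat that pattern by reflection. Repetition by reflection is familiar from chessboard estimates~\cite{FILS}, although we do not need reflection positivity.

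For the rest of this section, $A$ exceeds a large constant $A_0(d,q)$, and
\[
r=\lceil A^\kappa\rceil,\qquad b=\lceil\log^2A\rceil,\qquad J=r^{3d},\qquad R_1=r^{5d},\qquad R=r^{10d}.
\]

The \emph{standard column} is $\{0,1,2,\dots\}\times\{0,\dots,r\}^{d-1}$. Its \emph{rim} consists of the sites within distance $b$ of its lateral faces. In a coloring $\zeta$ of the column, a disagreeing edge is a \emph{rim edge} if both endpoints are in the rim, and an \emph{inner edge} otherwise. Let $I(\zeta)$ be the set of inner edges.

We call $\zeta$ a \emph{cap} if it equals $1$ on level $0$, has finite support, and every component of its disagreeing edges contains a rim edge. Its \emph{pattern} $\rho$ is its restriction to the rim, and $|\rho|$ is its number of rim edges. A cap is \emph{short} if it vanishes above level $J$. Define
\[
P(\rho)=e^{-(\beta+1)|\rho|}\sum_{\zeta\text{ cap with pattern }\rho}\wt(I(\zeta)).
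\]
Let $P^*$ be the maximum over $\rho$ of the same expression with the sum restricted to short caps, and let $\rho^*$ be a maximizer.

\begin{lemma}\label{lem:column}
For every pattern $\rho$, we have $P(\rho)\le3P^*$.
\end{lemma}

\begin{proof}
The cap that vanishes above level $0$ shows that $P^*\ge e^{-(\beta+1)(r+1)^{d-1}}$. Let $M=r^d$. At most $C^{|\rho|+j}$ caps with pattern $\rho$ have $j$ inner edges. Thus the caps with $|\rho|+j>M$ contribute at most
\[
\sum_{i>M}(Ce^{-\beta})^i\le e^{-\beta M/2}\le P^*
\]
to $P(\rho)$.

In any other cap, each disagreeing edge lies within $M$ levels of a rim edge. Keep level $0$ and all levels within $M+b$ of an endpoint of a rim edge. Delete the other levels, close the gaps, and pad with zeros on top. At most $M(2M+2b+2)+1\le J$ levels are kept, and the coloring is constant across each gap. The result is therefore a short cap $\zeta'$.

Its pattern $\rho'$ depends only on $\rho$, and $|\rho'|=|\rho|$. For fixed $\rho$, the map $\zeta\mapsto\zeta'$ is injective. It translates groups of inner edges that are at mutual distance at least $b$, both before and after the operation. Lemma~\ref{lem:psi} gives $\wt(I(\zeta))\le2\wt(I(\zeta'))$, so these caps contribute at most $2P^*$.
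\end{proof}

\subsection{Confining interfaces to a slab}

Write $D(i,j)=\{x\in D:i<x_1<j\}$, and put $\Delta=\beta A^{1-\kappa/2}$.

\begin{lemma}\label{lem:flatten}
Let $D$ be $A$-regular, and let $s$ be supported on level $0$ of $D$. Then
\[
\frac{Z_{D(0,\infty)}(s)}{Z_{D(0,\infty)}(0)}\le e^{\Delta}\,\frac{Z_{D(0,R)}(s)}{Z_{D(0,R)}(0)}.
\]
\end{lemma}

\begin{proof}
We may assume that $s\ne0$. Each level of $D$ has at most $A$ sites, since every line in direction $1$ that meets $D$ contains a boundary edge. By averaging, there is $m\in[R_1,R)$ such that at most $CA/R_1$ boundary edges of $D$ have an endpoint with level in the \emph{window} $(m-R_1,m]$.

Let $D^-=D(0,m+1)$. Fix a cube containing the $A^2$-neighborhood of $D$, and obtain $D^+$ from $D^-$ by adding all sites of this cube above level $m$. Set
\[
z^\pm=Z_{D^\pm}(s)/\Xi(\cP(D^\pm)).
\]
We have $Z_{D^+}(0)\ge\Xi(\cP(D^+))$. The complement of $D^-$ is connected, so $Z_{D^-}(0)=\Xi(\cP(D^-))$. By Lemma~\ref{lem:fkg}, it suffices to prove $z^+\le e^\Delta z^-$.

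\medskip\noindent\emph{Step 1: Discarding very large configurations.}
Summing over the contours that belong to $\cP(D^+)$ gives
\[
z^+=\sum_\eta\wt_{D^+}(\eta),
\]
where $\eta$ equals $s$ off $D^+$ and has no contour in $\cP(D^+)$.

Let $\gamma$ be a contour of such an $\eta$. Its interior contains a site $x\notin D^+$, necessarily with $0\le x_1\le m$. If $x\in D$, then $x_1=0$. If $x\notin D$, move downward from $x$. The value of $\sigma_\gamma$ cannot change before the path enters $D$, and it is zero at negative levels. So $\inn\gamma$ contains the outer endpoint of a boundary edge of $D$.

Thus every contour of $\eta$ has one of at most $2A$ specified sites in its interior. The terms with $H(\eta)>10dA$ therefore contribute at most $e^{-5d\beta A+2A}$. This is at most $z^-$, because
\[
z^-\ge\wt_{D^-}(s)\ge e^{-2d(\beta+1)A}.
\]
From now on we assume $H(\eta)\le10dA$. All disagreeing edges then lie within distance $CA$ of $D$.

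\medskip\noindent\emph{Step 2: Choosing where to cut.}
For each $\eta$, averaging gives a level $k\in(m-R_1+b,\,m-2J]$ such that at most $CAb/R_1$ disagreeing edges have an endpoint within distance $b$ of level $k$. It also gives a residue $o$ such that at most $CAb/r$ disagreeing edges have an endpoint within distance $b$ of the hyperplanes $x_i\equiv o\pmod r$, $2\le i\le d$. Call the edges of these two kinds \emph{special}.

The \emph{type} of $\eta$ consists of $k$, $o$, and the labeled special edges. Put $\theta=Ab/r$. There are at most $C\theta$ special edges, and at most $e^{C\theta\log A}$ types. Fix a type. It determines the colors on level $k$.

The hyperplanes divide $\Z^{d-1}$ into closed cells of side $r$, with neighboring cells sharing their faces. A cell $Q$ is \emph{good} if $\eta$ has one nonzero color throughout $\{k\}\times Q$, and $(m-R_1,m]\times Q\subseteq D$. It is \emph{bad} if it is not good and $\eta$ does not vanish on $\{k\}\times Q$.

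The number $G$ of good cells is at most $A/r$. A bad cell has either a disagreeing edge on level $k$ or a boundary edge of $D$ in its part of the window. Hence there are at most $CAb/R_1$ bad cells. The \emph{column} over $Q$ is $[k,\infty)\times Q$.

\medskip\noindent\emph{Step 3: An upper bound for one type.}
Let $\xi$ be the restriction of $\eta$ to levels at most $k$. Let $E_0$ be its set of disagreeing edges, and $E_0'$ the non-special ones. Define
\[
v(\xi)=\exp\big(-\beta|E_0|+\Psi_{D^-}(E_0')\big).
\]

On a good column, exchange the bottom color with the color $1$. The result is a cap. Indeed, a component without rim edges cannot connect through the monochromatic bottom level. It would thus be a contour of $\eta$ with interior in the column, and would belong to $\cP(D^+)$. The patterns $\rho_Q$ of these caps are determined by the type, and $\sum_Q|\rho_Q|\le C\theta$. Let $I_Q$ be their sets of inner edges.

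The sets $E_0'$ and $I_Q$ are at mutual distance at least $b$. Within distance $b$ of $E_0'$, the domains $D^+$ and $D^-$ agree. Within distance $b$ of $I_Q$, the domain $D^+$ agrees with $\Z^d$. By Lemma~\ref{lem:psi},
\[
\wt_{D^+}(\eta)\le2\,v(\xi)\,e^{-\beta|E_1|}\prod_{Q\text{ good}}\wt(I_Q),
\]
where $E_1$ consists of the disagreeing edges that are neither in $E_0$ nor in a good column.

A component of $E_1$ either contains a special edge or is a whole contour above level $k$. In the second case, the argument of Step 1 shows that its interior contains an endpoint of a boundary edge in the window. The sum of $e^{-\beta|E_1|}$ over the possible labeled sets $E_1$ is therefore at most $e^{C\theta}$.

The data $\xi$, the caps and $E_1$ determine $\eta$. Lemma~\ref{lem:column} now gives
\begin{equation}\label{eq:upper}
\sum_{\eta\text{ of this type}}\wt_{D^+}(\eta)\le e^{C\beta\theta}(P^*)^G\sum_\xi v(\xi),
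\end{equation}
where $\xi$ ranges over the restrictions that occur in this type.

\medskip\noindent\emph{Step 4: A matching lower bound in the slab.}
Take such a $\xi$. For each good cell, choose a short cap with pattern $\rho^*$. Index the cells by $\Z^{d-1}$, and reflect the cap in each coordinate in which the index of its cell is odd. Exchange the color $1$ with the color of the cell on level $k$, and place the result on its column.

Good cells that intersect have the same bottom color. By the reflections, their caps agree on all shared sites. We can therefore define $\eta'$ to equal $\xi$ on levels at most $k$, these caps on the good columns, and $0$ elsewhere. It equals $s$ off $D^-$.

The disagreeing edges of $\eta'$ are $E_0$, the inner edges $I_Q$ of the new caps, at most $G|\rho^*|$ rim edges, and some \emph{extra} edges. Every extra edge lies in the column of a bad cell, at levels at most $k+J+1$. So there are at most $CJr^{d-1}Ab/R_1\le C\theta$ extra edges. The $b$-neighborhood of each $I_Q$ lies in $D^-$. Lemma~\ref{lem:psi} gives
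\[
\wt_{D^-}(\eta')\ge e^{-C\beta\theta}\,v(\xi)\prod_{Q\text{ good}}e^{-(\beta+1)|\rho^*|}\wt(I_Q).
\]
Summing over all choices,
\begin{equation}\label{eq:lower}
\sum_{\eta'}\wt_{D^-}(\eta')\ge e^{-C\beta\theta}(P^*)^G\sum_\xi v(\xi).
\end{equation}

We claim that the left side is at most $z^-$. The number $\Xi(\cP(D^-))\wt_{D^-}(\eta')$ is the total weight of the configurations obtained by adding to $\eta'$ a family of mutually non-touching contours of $\cP(D^-)$ that do not touch it. It is enough to recover $\eta'$ from such a configuration.

Let $B$ consist of the special edges in $E_0$, the rim edges of the new caps, and the extra edges. This set depends only on the type and on $\rho^*$, and all its edges disagree in $\eta'$. A contour of $\eta'$ that avoids $B$ lies in $E_0'$. It is then a contour of some $\eta$ from Step 1, and is not in $\cP(D^-)$. Thus the contours of $\eta'$ are exactly those that meet $B$ or are not in $\cP(D^-)$. This proves the claim.

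Combining~\eqref{eq:upper} and~\eqref{eq:lower} and summing over types, we get
\[
z^+\le\big(1+e^{C\beta\theta\log A}\big)z^-\le e^\Delta z^-.\qedhere
\]
\end{proof}

\subsection{A ratio bound between distant layers}

\begin{lemma}\label{lem:ratio}
Let $D$ be $A$-regular. Let $\pi(s,u)$ be the joint law under $\mu_D$ of the colors on two levels at distance $R$, with marginals $\pi_1$ and $\pi_2$. Then for all $s,u$,
\[
\pi(s,u)\ge e^{-2\Delta}\pi_1(s)\pi_2(u).
\]
\end{lemma}

\begin{proof}
Translate the levels to $0$ and $R$. Up to a factor depending only on $s$ and a factor depending only on $u$, the probability $\pi(s,u)$ equals $Z_{D(0,R)}(s+u)$. Lemma~\ref{lem:fkg} gives
\begin{equation}\label{eq:four}
\pi(s,u)\pi(0,0)\ge\pi(s,0)\pi(0,u).
\end{equation}
Summing over $s$ and $u$ shows that $\pi(0,0)\ge\pi_1(0)\pi_2(0)$.

The ratio $\pi(s,0)/\pi_1(s)$ is proportional to $Z_{D(0,R)}(s)/Z_{D(0,\infty)}(s)$. Applying Lemma~\ref{lem:flatten} to $D$ and to its reflection, we obtain
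\[
\frac{\pi(s,0)}{\pi_1(s)}\ge e^{-\Delta}\frac{\pi(0,0)}{\pi_1(0)},\qquad
\frac{\pi(0,u)}{\pi_2(u)}\ge e^{-\Delta}\frac{\pi(0,0)}{\pi_2(0)}.
\]
Substituting these into~\eqref{eq:four} proves the lemma.
\end{proof}

\section{Mixing of the small contours}\label{sec:lsi}

\subsection{Relaxation with a monochromatic boundary}

We sweep across the domain with overlapping slabs. Slab dynamics were used for the Ising model with plus boundary by Martinelli~\cite{Martinelli} and Sugimine~\cite{Sugimine}. Here Lemma~\ref{lem:ratio} takes the place of their monotone couplings.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Suppose that, in one unit of time, each site of $D$ is updated exactly once, in lexicographic order. If all earlier sites received color $0$, then the current site has at least $d$ neighbors of color $0$. It then receives color $0$ with probability at least $1/q$. Hence the all-$0$ configuration is reached from any start with probability bounded below in terms of $A,d,q$. This Doeblin condition gives the bound $C_A$. It also gives the second bound when $A\le A_0$.

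Let $A>A_0$, and let $B_j=D(jR,(j+2)R)$. We first bound the relaxation time in $B=B_j$ under any boundary condition. We may assume $B\neq\emptyset$, and we have $|B|\le2RA$. Choose a grid of mesh $K=\lceil|B|^{1/(d+1)}\rceil$ that cuts at most $d|B|/K$ edges of $B$, and list the sites of $B$ one grid cube at a time. Every initial segment of this list is joined to the rest of $B$ by at most
\[
w=d|B|/K+dK^d\le CA^{1-1/(2d+2)}
\]
edges.

We use the canonical paths of~\cite{BKMP}: pass from $\sigma$ to $\tau$ by changing the sites in the listed order. If $\eta$ is an intermediate state and $\bar\eta$ is the complementary hybrid, then the Gibbs weights satisfy $\mu(\sigma)\mu(\tau)\le e^{2\beta w}\mu(\eta)\mu(\bar\eta)$. A transition and $\bar\eta$ determine $(\sigma,\tau)$. Every single-site transition has rate at least $e^{-2d\beta}/q$. Therefore
\begin{equation}\label{eq:slab}
\mu_D(\Var_{B_j}g)\le q|B_j|e^{2\beta(w+d)}\,\cE_D(g),
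\end{equation}
where $\Var_{B_j}$ is the variance given the colors off $B_j$.

Now take independent $\sigma,\tau\sim\mu_D$. Let $\eta_j$ equal $\tau$ on levels at most $jR$ and $\sigma$ on levels at least $(j+1)R$. Sample the levels in between from the conditional distribution. By the Markov property and Lemma~\ref{lem:ratio}, the law of $\eta_j$ has density at most $e^{2\Delta}$ with respect to $\mu_D$.

The configurations $\eta_j$ and $\eta_{j+1}$ agree off $B_j$. Comparing both values of $g$ with its conditional mean given the colors off $B_j$, we get
\[
\E\big(g(\eta_j)-g(\eta_{j+1})\big)^2\le4e^{2\Delta}\mu_D(\Var_{B_j}g).
\]
The sequence $(\eta_j)$ goes from $\sigma$ to $\tau$ in at most $A+3$ steps. Cauchy--Schwarz and~\eqref{eq:slab} complete the proof.
\end{proof}

\subsection{A log-Sobolev inequality for the gas}

For the gas $\pi$ on $\cP$, define
\[
\cD_\gamma(g)=\sum_{\omega\ni\gamma}\pi(\omega)\big(g(\omega)-g(\omega\setminus\gamma)\big)^2.
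\]
The next proof uses induction with averaging over one revealed variable, as in Lee and Yau~\cite{LeeYau}.

\begin{lemma}\label{lem:gas}
If all contours in $\cP$ have size at most $\ell$, then $\Ent_\pi(g^2)\le C\beta\ell\sum_\gamma\cD_\gamma(g)$.
\end{lemma}

\begin{proof}
For an edge $e$, let $\xi_e$ be the contour of the gas containing $e$, or $\emptyset$ if there is none. We first prove that, for some $K\le C\beta\ell$ independent of $\cP$,
\begin{equation}\label{eq:local}
\sum_e\Ent_\pi\big(\pi(g^2\mid\xi_e)\big)\le K\sum_\gamma|\gamma|\,\cD_\gamma(g).
\end{equation}

For $\cQ\subseteq\cP$, let $\|\cdot\|_\cQ$ be the $L^2$ norm for the gas on $\cQ$. Let $\cQ^e$ be the contours of $\cQ$ not containing $e$, and $\cQ^\gamma$ those not touching $\gamma$. Define
\[
v(\cQ,e)=\sum_{\gamma\in\cQ:\,e\in\gamma}w_\gamma\,\Xi(\cQ^\gamma)\Big(\|g(\cdot\cup\gamma)\|_{\cQ^\gamma}-\|g\|_{\cQ^e}\Big)^2,
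\qquad v(e)=\max_{\cQ\subseteq\cP}v(\cQ,e).
\]
Under the gas on $\cQ$, let $h=\E[g^2\mid\xi_e]^{1/2}$, viewed as a function of $\xi_e$. Then $v(\cQ,e)/\Xi(\cQ)=\E(h-h(\emptyset))^2$. Consequently,
\begin{equation}\label{eq:onestep}
\Xi(\cQ)\Var(h)\le v(e),\qquad \Xi(\cQ)\big(\|g\|_\cQ-\|g\|_{\cQ^e}\big)^2\le v(e).
\end{equation}

Let $\bar\gamma$ be the set of edges touching $\gamma$. If $e\in\gamma$, we can pass from $\cQ^e$ to $\cQ^\gamma$ by forbidding the edges of $\bar\gamma$ one at a time. Every intermediate partition function is at least $\Xi(\cQ^\gamma)$. By~\eqref{eq:onestep} and Cauchy--Schwarz,
\[
\Xi(\cQ^\gamma)\big(\|g\|_{\cQ^\gamma}-\|g\|_{\cQ^e}\big)^2\le|\bar\gamma|\sum_{e'\in\bar\gamma}v(e').
\]
The triangle inequality also gives
\[
w_\gamma\,\Xi(\cQ^\gamma)\big(\|g(\cdot\cup\gamma)\|_{\cQ^\gamma}-\|g\|_{\cQ^\gamma}\big)^2\le\Xi(\cP)\,\cD_\gamma(g).
\]
It follows that
\[
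v(e)\le2\,\Xi(\cP)\sum_{\gamma\ni e}\cD_\gamma(g)+2\sum_{\gamma\ni e}w_\gamma|\bar\gamma|\sum_{e'\in\bar\gamma}v(e').
\]
For large $\beta$, we have $\sum_{\gamma:\,e'\in\bar\gamma}w_\gamma|\gamma||\bar\gamma|\le1/4$ for each $e'$. Summing over $e$ and absorbing the last term gives
\[
\sum_ev(e)\le4\,\Xi(\cP)\sum_\gamma|\gamma|\,\cD_\gamma(g).
\]
On a probability space with smallest atom $\pi_*$, one has $\Ent(h^2)\le C\log(e/\pi_*)\Var(h)$; see~\cite[Appendix]{DSC}. By Lemma~\ref{lem:psi}, every possible value of $\xi_e$ has probability at least $e^{-(\beta+1)\ell}$. Together with~\eqref{eq:onestep}, this proves~\eqref{eq:local}.

We now prove the lemma with constant $K$, by induction on $|\cP|$. The case $\cP=\emptyset$ is trivial. Let $M$ be the number of edges that belong to some contour of $\cP$. For each such $e$, conditioning on $\xi_e$ leaves a gas on a proper subset of $\cP$. The chain rule and the induction hypothesis give
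\[
\Ent_\pi(g^2)\le K\sum_{\gamma\not\ni e}\cD_\gamma(g)+\Ent_\pi\big(\pi(g^2\mid\xi_e)\big).
\]
Sum over these $M$ edges and apply~\eqref{eq:local}. The coefficient of $\cD_\gamma(g)$ is $K(M-|\gamma|)+K|\gamma|=KM$, as required.
\end{proof}

\subsection{Boosting to arbitrary volume}

Let $U$ be $\ell$-admissible and $n\ge20\ell$. Let $\cP_\ell(U)$ be the set of small contours with interior in $U$.

Suppose that $\sigma$ vanishes off $U$ and that $\gamma$ is a small contour of $\sigma$. Then $\sigma_\gamma$ is constant on each component of $\T\setminus U$. No such component fits in the bounding box of $\gamma$, so $\gamma\in\cP_\ell(U)$. Thus small contours can be added and removed without violating the boundary condition. We conclude that under $\mu_U$,
\begin{equation}\label{eq:gasgivenY}
\text{given $Y$, the small contours form the gas on }\{\gamma\in\cP_\ell(U):\gamma\text{ does not touch }Y\}.
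\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:lsi}]
By~\eqref{eq:gasgivenY} and Lemma~\ref{lem:gas},
\begin{equation}\label{eq:contourform}
\mu_U\big[\Ent(g^2\mid Y)\big]\le C\beta\ell\sum_\sigma\ \sum_{\gamma\text{ small contour of }\sigma}\mu_U(\sigma)\big(g(\sigma)-g(\sigma-\sigma_\gamma)\big)^2.
\end{equation}
Treating each $\gamma$ separately would cost a factor $e^{C\ell}$, so we group the contours by their coarse shape.

Let $K=\lceil\ell^\alpha\rceil$, and divide $\T$ into a grid of boxes with sides in $[K,2K]$. The \emph{shape} $\Lambda$ of $\gamma$ is the union of the boxes that meet $\inn\gamma$. Its bounding box $\Lambda^\square$ has side at most $6\ell$.

The boxes that meet $\gamma$ form a connected family of at most $C\ell/K$ boxes, where diagonal contact is allowed. The remaining sites form at most $C\ell/K$ components, each contained in $\inn\gamma$ or disjoint from it. Hence
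\begin{equation}\label{eq:shape}
|\Lambda\setminus\inn\gamma|\le C\ell K^d,
\end{equation}
and each site belongs to $\Lambda^\square$ for at most $C\ell^de^{C\ell/K}$ shapes.

The gradient of $\sigma-\sigma_\gamma$ vanishes on all edges touching $\gamma$. So $\sigma-\sigma_\gamma$ has a single color $i$ on the endpoints of $\gamma$. In particular, $\sigma=i$ at every site outside $\inn\gamma$ that is adjacent to $\inn\gamma$. Fix $\Lambda$ and $i$, and consider the terms of~\eqref{eq:contourform} with this shape and color.

For any $\sigma$, let $O$ be the smallest set containing $\T\setminus\Lambda^\square$ that is closed under the following rule:
\begin{center}
if $x\in O$, $y\sim x$, and either $\sigma(x)\ne i$ or $y\notin\Lambda\cap U$, then $y\in O$.
\end{center}
Let $D(\sigma)=\T\setminus O$, viewed as a subset of $\Z^d$. Its complement is connected, and its outer boundary has color $i$. Each component of $\T\setminus U$ leaves $\Lambda^\square$, by admissibility, and is therefore contained in $O$. Thus $D(\sigma)\subseteq U$. The event $D(\sigma)=D$ depends only on the colors off $D$. Given $D(\sigma)$ and those colors, the configuration on $D(\sigma)$ is a Potts model with boundary color $i$. Let $\bar g$ be the corresponding conditional mean of $g$.

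Suppose that $(\sigma,\gamma)$ is one of our terms. The set $O$ cannot enter $\inn\gamma$, since $\inn\gamma\subseteq\Lambda\cap U$ and its outer boundary has color $i$. Therefore $\sigma$ and $\sigma-\sigma_\gamma$ have the same $D$ and the same $\bar g$. Every boundary edge of $D$ either belongs to $\gamma$ or has its inner endpoint in $\Lambda\setminus\inn\gamma$. By~\eqref{eq:shape}, the set $D$ is $A$-regular with $A=C\ell K^d$.

A configuration has at most $C\ell^d$ contours of shape $\Lambda$. Also $\mu_U(\sigma)=w_\gamma\mu_U(\sigma-\sigma_\gamma)$, and the weights of all contours of shape $\Lambda$ sum to at most $C\ell^d$. Comparing both values of $g$ with $\bar g$, our terms sum to at most
\[
C\ell^d\,\mu_U\big[(g-\bar g)^2\,\mathbf 1\{D\text{ is $A$-regular}\}\big]
\le C\ell^d\,\tau(A)\sum_{x\in\Lambda^\square\cap U}\mu_U(\Var_xg),
\]
where $\tau(A)$ is the constant in Proposition~\ref{prop:gap}. Summing over $\Lambda$ and $i$ proves the inequality with
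\[
T(\ell)=C\beta\ell^{2d+1}e^{C\ell/K}\tau(A).
\]
Finally, $A\le C\ell^{1+\kappa/4}$, so $A^{1-\kappa/2}\le C\ell^{1-\alpha}$. Both bounds on $T(\ell)$ follow.
\end{proof}

\section{Persistence of localization}\label{sec:persist}

The large contours in a region are determined by the updates in its backward light cone. We freeze the sites outside that cone at color $0$, and apply the hypothesis of Proposition~\ref{prop:persist} to the smaller system.

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
Divide $\T$ into a grid of boxes with sides in $[L,2L]$. Two boxes are neighbors if their distance is at most one. For a set $S$ of boxes, $|S|$ is the number of boxes in it, and $\bar S$ is $S$ together with its neighbors. We also use the same letter for the union of the boxes. For a family $Y$ of large contours, let $|Y|$ be its total size, and let $S(Y)$ be the set of boxes containing an endpoint of one of its edges.

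\medskip\noindent\emph{Step 1: Equilibrium weights.}
For $\ell$-admissible $V$, define
\[
m_V(Y)=\exp\big(-\beta|Y|+\Psi_{\cP_\ell(V)}(Y)\big).
\]
By~\eqref{eq:gasgivenY}, we have $\mu_V(Y)=m_V(Y)/M_V$ for each possible value of $Y$, where $M_V$ is the sum of the weights of these values.

The sum of $e^{-\beta|\gamma|/2}$ over large contours with a given endpoint is at most $e^{-\beta\ell/4}$. Hence
\begin{equation}\label{eq:MV}
1\le M_V\le\exp\big(e^{-\beta\ell/4}|V|\big).
\end{equation}
A large contour meets at most $C|\gamma|/\ell$ boxes, so $|Y|\ge c\ell|S(Y)|$. Using $(2L)^d\le e^{\beta\ell/4}$, we obtain
\begin{equation}\label{eq:peierls}
\sum_{Y:\,S(Y)=S}m_U(Y)\le e^{-c\beta\ell|S|}.
\end{equation}

\medskip\noindent\emph{Step 2: The backward light cone.}
Place rate-one Poisson clocks at all sites of $\T$, with an independent uniform variable at each ring. Use them to run the dynamics $X^V$ on every $V$, started from the all-$0$ configuration. For $V=\T$, this start gives the gradient the same law as the start $\nu_0$.

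Fix $S\ne\emptyset$. The \emph{cone} consists of all sites $x_0$ for which there is a nearest-neighbor path $x_0,x_1,\dots,x_j$, with $j\ge0$ and $x_j\in\bar S$, along which $x_1,\dots,x_j$ ring at increasing times in $[0,t]$. Let $\cW\supseteq\bar S$ be the set of boxes that meet the cone. On the event $\cW=W$,
\begin{equation}\label{eq:agree}
X_t^U=X_t^{U\cap W}\quad\text{on }\bar S.
\end{equation}
The set $U\cap W$ is $\ell$-admissible, since $L>6\ell$. Every component of $\cW$ meets $S$, so $\cW$ has at most $C^j$ possible values of size $j$.

All but at most $5^d|S|$ boxes of $\cW$ are at distance more than $L$ from $\bar S$. Each such box contains the start of a path of $L$ successive rings. For a given box, this event has probability at most
\[
(2L)^d\frac{(2dt)^L}{L!}\le e^{-L},
\]
and it depends only on the clocks in that box and its neighbors. From any family of boxes we can select a $5^{-d}$ fraction with disjoint neighborhoods. Therefore
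\begin{equation}\label{eq:cone}
\Pb(\cW=W)\le\exp\big(-cL(|W|-5^d|S|)_+\big).
\end{equation}

\medskip\noindent\emph{Step 3: Applying the hypothesis inside the cone.}
Fix $W$ and put $V=U\cap W$. For $Y$ with $S(Y)=S$, let $\cA_Y$ be the event that the large contours with an endpoint in $S$ are exactly those of $Y$. These events are disjoint. They are determined by the colors on $\bar S$, because one can decide whether a contour is large by exploring $\ell+1$ of its edges.

Summing over the other large contours as in~\eqref{eq:MV}, we get $\mu_V(\cA_Y)\le e^{|W|}m_V(Y)$. The domains $U$ and $V$ agree within distance $L$ of $Y$, and $|Y|\le d(2L)^d|S|$. Item 3 of Lemma~\ref{lem:psi} therefore gives
\begin{equation}\label{eq:compare}
\mu_V(\cA_Y)\le e^{2|W|}m_U(Y).
\end{equation}

Define
\[
\phi_W(Y)=\frac{\Pb\big(Y_\ell(X_t^U)=Y,\ \cW=W\big)}{m_U(Y)},\qquad
\|\phi\|_s^s=\sum_{Y:\,S(Y)=S}m_U(Y)\,\phi(Y)^s.
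\]
By~\eqref{eq:agree}, the numerator is at most $\mu_V(f_t^V\mathbf 1_{\cA_Y})$. Now use~\eqref{eq:compare}, Jensen's inequality on each $\cA_Y$, and the hypothesis $F_{p'}(V,t)\le|V|/(2L)^d\le|W|$. This gives
\begin{equation}\label{eq:high}
\|\phi_W\|_{p'}^{p'}\le e^{4|W|}\sum_Y\mu_V(\cA_Y)\,\mu_V(f_t^V\mid\cA_Y)^{p'}\le e^{5|W|}.
\end{equation}

\medskip\noindent\emph{Step 4: Interpolation.}
There are two bounds on $\|\phi_W\|_1$. It is at most the probability in~\eqref{eq:cone}. By H\"older's inequality, \eqref{eq:peierls} and~\eqref{eq:high}, it is also at most $e^{C|W|-c\beta\ell|S|}$. Taking the geometric mean, and using $L\ge\beta\ell$, we find
\[
\|\phi_W\|_1\le e^{(C-c\beta\ell)|W|}.
\]
Let $\vartheta=\delta/(p'-1)\ge\delta/2$. Another application of H\"older's inequality gives
\[
\|\phi_W\|_p^p\le\|\phi_W\|_1^{\vartheta}\,\big(\|\phi_W\|_{p'}^{p'}\big)^{1-\vartheta}\le e^{(C-c\delta\beta\ell)|W|}.
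\]
Let $\nu$ be the law of $Y_\ell(X_t^U)$. Then $\nu/m_U=\sum_W\phi_W$. If $C_1$ is large, the triangle inequality yields
\[
\sum_{Y:\,S(Y)=S}\nu(Y)^pm_U(Y)^{1-p}
\le\Big(\sum_{j\ge|S|}C^je^{(C-c\delta\beta\ell)j/p}\Big)^p
\le e^{-c'\delta\beta\ell|S|},
\]
with $c'=c'(d,q)>0$. The same final bound is trivial for $S=\emptyset$.

At most $(2d+1)|U|$ boxes can contain an endpoint of a disagreeing edge. Summing over $S$, we obtain
\[
e^{G_p(U,t)}=M_U^{p-1}\sum_Y\nu(Y)^pm_U(Y)^{1-p}
\le M_U^{2}\big(1+e^{-c'\delta\beta\ell}\big)^{(2d+1)|U|}.
\]
By~\eqref{eq:MV}, the proposition follows with $c_1$ small and $C_1$ large.
\end{proof}

\section{Recursion to almost linear mixing time}\label{sec:recursion}

\subsection{Decay at one scale}

The following is the usual derivation of $L^p$ decay from a log-Sobolev inequality, carried out conditionally on the large contours.

\begin{lemma}\label{lem:decay}
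Let $n\ge20\ell$, let $U$ be $\ell$-admissible, and let $2\le p\le3$. Then
\[
\frac{d}{dt}F_p(U,t)\le-\frac{F_p(U,t)-G_p(U,t)}{T(\ell)}.
\]
\end{lemma}

\begin{proof}
Write $f=f_t^U$. We use reversibility and the Stroock--Varopoulos inequality
\[
(x-y)(x^{p-1}-y^{p-1})\ge\frac{4(p-1)}{p^2}\big(x^{p/2}-y^{p/2}\big)^2,\qquad x,y\ge0.
\]
Together with Proposition~\ref{prop:lsi}, they give
\begin{equation}\label{eq:derivative}
\frac d{dt}F_p\le-\frac{4(p-1)}p\,\frac{\cE_U(f^{p/2})}{\mu_U(f^p)}
\le-\frac{4(p-1)}{p\,T(\ell)}\,\frac{\mu_U[\Ent(f^p\mid Y)]}{\mu_U(f^p)}.
\end{equation}
On any probability space, Jensen's inequality for $\log f^{1-p}$ under the measure tilted by $f^p$ gives
\[
(p-1)\Ent(f^p)\ge\E[f^p]\log\frac{\E[f^p]}{(\E f)^p}.
\]
Apply this conditionally on $Y$, and average with the log-sum inequality. The result is
\[
(p-1)\,\mu_U[\Ent(f^p\mid Y)]\ge\mu_U(f^p)\,(F_p-G_p).
\]
Substituting into~\eqref{eq:derivative} proves the lemma, since $4/p\ge1$.
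\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\ell_1$ be a large integer, to be chosen in terms of $d$ and $q$. Put $p_0=3$, $t_0=0$ and $h_0=e^{-\beta/2}$. For $k\ge1$, define
\begin{align*}
\ell_k&=2^{k-1}\ell_1, & \delta_k&=\ell_k^{-\alpha/2}, & p_k&=p_{k-1}-\delta_k,\\
t_k&=t_{k-1}+\beta\ell_kT(\ell_k), & L_k&=\lceil50dt_k\rceil, & h_k&=2\exp\big(-c_1\beta\ell_k^{1-\alpha/2}\big).
\end{align*}

\medskip\noindent\emph{Choice of constants.}
Proposition~\ref{prop:lsi} gives
\begin{equation}\label{eq:Lk}
(2L_k)^d\le\exp\big(C\beta\ell_k^{1-\alpha}\big),
\end{equation}
with $C$ independent of $\ell_1$ and $\beta$. We can therefore choose $\ell_1$, independently of $\beta$, so that $\sum_k\delta_k\le1$ and
\begin{equation}\label{eq:closing}
\delta_k\beta\ell_k\ge C_1,\qquad(2L_k)^d\le e^{\beta\ell_k/4},\qquad h_{k-1}(2L_k)^d\le1 .
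\end{equation}
At this point the first two inequalities hold for $k\ge1$ and the third holds for $k\ge2$. For the remaining case, the other bound in Proposition~\ref{prop:lsi} shows that $L_1\le C'\beta^2$, with $C'$ depending only on $\ell_1,d,q$. So the third inequality also holds for $k=1$ once $\beta\ge\beta_0(d,q)$.

\medskip\noindent\emph{Base case.}
For any $U$, the initial law is $\mu_U$ conditioned on having no contours. That event has probability at least $\exp(-Ce^{-\beta}|U|)$. Hence $F_3(U,0)\le2Ce^{-\beta}|U|\le h_0|U|$.

\medskip\noindent\emph{Inductive step.}
We show that for every $k\ge1$ with $L_k\le n$,
\begin{equation}\label{eq:induction}
F_{p_k}(U,t_k)\le h_k|U|\qquad\text{for all $\ell_k$-admissible }U.
\end{equation}
Let $t\in[t_{k-1},t_k]$. By the previous step, monotonicity in time, and~\eqref{eq:closing}, every $\ell_k$-admissible $V$ satisfies
\[
F_{p_{k-1}}(V,t)\le h_{k-1}|V|\le|V|/(2L_k)^d.
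\]
The conditions~\eqref{eq:conditions} hold with $\ell=\ell_k$, $L=L_k$ and $\delta=\delta_k$. Proposition~\ref{prop:persist} therefore gives $G_{p_k}(U,t)\le h_k|U|/2$ throughout this time interval. Integrating Lemma~\ref{lem:decay}, we obtain
\[
F_{p_k}(U,t_k)\le\tfrac12h_k|U|+e^{-\beta\ell_k}h_{k-1}|U|\le h_k|U|.
\]
This proves~\eqref{eq:induction}.

\medskip\noindent\emph{Conclusion.}
Let $\max\{3,t_1\}\le t\le n/(60d)$, and choose $k$ with $t_k\le t<t_{k+1}$. Then $L_k\le n$, so $F_2(\T,t)\le h_kN$. By~\eqref{eq:Lk}, we have $\log t\le C\beta\ell_k^{1-\alpha}$. Since $(1-\alpha/2)/(1-\alpha)\ge1+\alpha/2$, it follows that
\[
h_k\le2\exp\big(-c_\beta(\log t)^{1+\alpha/2}\big)
\]
for some $c_\beta>0$. Times below $t_1$ are covered by the base case, after enlarging the constant in the theorem. This proves the torus statement with $a=\alpha/4$.

For a cube with boundary color $0$ and a given time $t$, embed the cube in a torus so large that $L_k\le n$ and the cube is $\ell_k$-admissible. Then apply~\eqref{eq:induction} in the same way.
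\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=\lceil\exp(C'(\log N)^{1/(1+2a)})\rceil$, with $C'$ large in terms of $d,q,\beta$. For large $n$, Theorem~\ref{thm:decay} applies and gives $\mu(f_t^2)-1\le N^{-20}$.

The matrix $P$ is an average of orthogonal projections in $L^2(\mu)$, so its eigenvalues $\lambda$ lie in $[0,1]$. The continuous-time generator is $N(P-I)$, and $\lambda^{Nt}\le e^{-Nt(1-\lambda)}$. By the spectral theorem and Cauchy--Schwarz,
\[
\|\nu_0P^{Nt}-\mu\|_{\mathrm{TV}}\le\tfrac12\sqrt{\mu(f_t^2)-1}\le N^{-10}.
\]
Since $1/(1+2a)\le1-a$, the theorem follows.
\end{proof}

\end{document}
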